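\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oe}{\mathcal O_\varepsilon}
\newcommand{\mP}{\overline\Pi}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi.}
\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{D}[thm]{Definition}

\title[A uniform radius for non-density]
{Non-dense subsets of varieties in an abelian variety:\\ a uniform radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
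\maketitle

Let $V$ be a transverse subvariety of dimension $d$ of an abelian variety $A$ of dimension $g$ over $\Qb$. Consider the points of $V$ within N\'eron--Tate distance $\varepsilon$ of an abelian subvariety of codimension at least $d+1$, translated by a point of a group $\Gamma$ of finite rank. We prove that they are not Zariski dense in $V$ for $\varepsilon=c(g)(\deg V)^{-\kappa(g)}$, with effectively computable constants.

We assume no bound for the height of the points and no non-degeneracy of $V$. The radius depends only on $g$ and $\deg V$. An example shows that $\kappa(g)\ge (g-1)/2$ is necessary. We do not determine the best exponent.

\section{Introduction}

Unless we say otherwise, varieties are irreducible and, like their points, are defined over $\Qb$. Let $A$ be an abelian variety of dimension $g$ with a symmetric ample line bundle $L$, and let $\|x\|^2$ be the associated N\'eron--Tate height. A proper subvariety $V$ of $A$, of dimension $d$, is called
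\begin{itemize}
\item transverse, if no translate of a proper abelian subvariety contains it;
\item weak-transverse, if no proper algebraic subgroup contains it.
\end{itemize}
For $F\subset A$ and an integer $r$, put
$$S_r(V,F)=V\cap\bigcup_{\cod B\ge r}(B+F),$$
the union being over abelian subvarieties $B$ of $A$. Let $\Oe$ be the set of points of norm at most $\varepsilon$. For a subgroup $\Gamma$ of finite rank, let $\Gamma_\varepsilon=\Gamma+\Oe$.

Viada \cite[Theorem 1.1]{V09} studied $S_{d+1}(V,\Oe)$ for $V$ weak-transverse, and $S_{d+1}(V,\Gamma_\varepsilon)$ for $V$ transverse, in a power of an elliptic curve without C.M. She proved that the points of norm at most $K$ in these sets are not dense in $V$, for a radius $\varepsilon$ which depends on $A$, $V$, $\Gamma$ and $K$. She expected that the bound $K$ could be removed. We remove it, in every abelian variety, and in the transverse case we find a radius which depends only on $g$ and on the degree of $V$.

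\begin{thm}\label{main}
There are effectively computable numbers $c(g),\kappa(g)>0$, depending only on $g$, such that the following holds.
\begin{enumerate}
\item If $V$ is weak-transverse, then $S_{d+1}(V,\Oe)$ is not Zariski dense in $V$ for some $\varepsilon>0$.
\item If $V$ is transverse and
$$\varepsilon=\frac{c(g)}{(\deg_LV)^{\kappa(g)}},$$
then $S_{d+1}(V,\Gamma_\varepsilon)$ is not Zariski dense in $V$, for every $\Gamma$ of finite rank.
\end{enumerate}
\end{thm}

No such formula can hold in part i, since $V$ may be a point of small height. The theorem contains \cite[Conjecture 1.2]{V09}. In a power $E^g$ with the product polarization, part ii has a concrete consequence: outside a proper closed subset of $V$, the matrix of N\'eron--Tate pairings of the $g$ coordinates of a point has at least $g-d$ eigenvalues $\ge\varepsilon^2/g$.

Let us compare this with earlier work. Viada \cite{V10} extended her theorem on points of bounded height to abelian varieties in which an effective Bogomolov bound is available, such as that of Galateau \cite{Gal}. Bounds for the height are due to R\'emond \cite{Rem} and Habegger \cite{Hab}. They require all images of $V$ in quotients of $A$ to have the largest possible dimension. For $\varepsilon=0$ and arbitrary $A$, Habegger and Pila \cite{HP} proved non-density in bounded height. A recent preprint of OpenAI \cite{OAI} proves both parts of Theorem \ref{main} for $\varepsilon=0$, and deduces the Zilber--Pink Conjecture for abelian varieties over $\Qb$.

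If $d+1$ is replaced by $g$, the existence of a radius is the Mordell--Lang plus Bogomolov Theorem of Poonen \cite{Poo} and Zhang \cite{Z00}. For the Bogomolov problem itself, David and Philippon \cite{DP} gave bounds polynomial in the degree, and Gao, Ge and K\"uhne \cite{GGK} gave bounds uniform in $A$. Part ii has both features, in the optimal codimension $d+1$.

The theorem has two limitations. The exceptional closed set, and the radius in part i, are not effective. Moreover our exponent $\kappa(g)$ is very large. In section \ref{example} we show that the best exponent is at least $\frac12\cod V$, whereas the exponent in the effective Bogomolov Conjecture is $1/(2\cod V)$. We expect $\frac12\cod V$ to be the truth, but we have not proved this.

The frame of the proof is taken from \cite{OAI}. One splits a generic sequence according to the growth of the heights of its coordinates, and repeats the slower coordinates in each faster block. One then passes to minimal products through the points and applies the method of Vojta and Faltings \cite{Fal}. We prove all that we need of this, because we must keep the exact constant in one height inequality. No result of \cite{OAI} is assumed.

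The new ingredient is Proposition \ref{bog}, a Bogomolov type bound for the image of $V\times Y$ under a homomorphism $\phi$. As in the work of Ullmo \cite{Ull} and Zhang \cite{Z98}, and in \cite{OAI}, it comes from comparing measures. The difficulty is that we have no control on the degree of $Y$, nor on how close $\phi$ is to dropping rank. The bound must be independent of both. We test the measures against the Gauss map of a suitable quotient of $V$, and we estimate the error by the arithmetic Hodge index theorem. The use of this theorem goes back to the case of curves, see \cite{Z10}.

Section 2 contains the notation and the geometric tools. Section 3 describes the four steps of the proof and carries out the first three. The fourth occupies section 4. We finish the proof in section 5 and discuss the exponent in section 6.

\section{Preliminaries}

Replacing $L$ by $L^{\otimes 4}$, which only affects $c(g)$, we take $L$ very ample. We fix an embedding $\Qb\subset\C$. Every abelian variety $G$ below is a product of abelian subvarieties of $A$, and $L$ also denotes the induced bundle on $G$. Tangent spaces of subvarieties of $G$ are regarded as subspaces of $\Lie G$.

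\subsection{Real homomorphisms}
The space $G(\Qb)\otimes\R$ carries the N\'eron--Tate scalar product, and $\Lie G$ carries the Riemann form. A \emph{real} homomorphism is an element $\phi$ of $\Hom(G,G')\otimes\R$, and a \emph{rational} one is an element of $\Hom(G,G')\otimes\Q$. It acts on both spaces, and its Rosati dual $\phi^*$ is its adjoint on both. Ranks, kernels, images and operator norms refer to the complex Lie algebras. All projectors are orthogonal.

The square root and the spectral projectors of a semipositive real endomorphism are polynomials in it. Hence the projectors on the kernel and on the image of $\phi$ are real endomorphisms, and $\|\phi x\|\le\|\phi\|\,\|x\|$. The rational projectors are the projectors $\pi_B$ on abelian subvarieties $B$.

For a complex linear map $\phi$ from $\Lie G$ to a Hermitian space, $|\phi|^2$ denotes the invariant $(1,1)$-form attached to $v\mapsto|\phi v|^2$. It is normalized by $|\mathrm{id}|^2=c_1(L)$, which we also write $L$. For a $1$-cycle $C$ with real coefficients there is a self-adjoint real endomorphism $\alpha_C$ with
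\begin{equation}\label{mats}
|\phi|^2\cdot C=\tr(\phi\,\alpha_C\,\phi^*)
\end{equation}
for all such $\phi$. It is integral if $C$ is. For a curve it is, up to sign, the composite $G\to\hat G\to\mathrm{Jac}(C)\to G$; see \cite[5.4 and 11.6]{BL}.

\begin{lem}\label{span}
Let $F$ be a complex subvariety of $G$ of degree $D$, and let $g'=\dim G$. The tangent spaces of $F$ at smooth points span the Lie algebra of an abelian subvariety $\langle F\rangle$, and $F$ lies in a translate of $\langle F\rangle$. Moreover:
\begin{enumerate}
\item $e(1-\pi_{\langle F\rangle})$ is integral for a positive integer $e\le D^{2g'}$;
\item if $\dim F>0$ and $\phi=\phi\pi_{\langle F\rangle}$, then $|\phi|^2\cdot L^{\dim F-1}\cdot F\ge D^{-2g'}\|\phi\|^2$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $\dim F>0$. Let $\alpha=\alpha_C$ for $C=L^{\dim F-1}\cdot F$. By \eqref{mats}, $\alpha$ is semipositive of trace $D$, and a linear form kills its image if and only if it kills the tangent spaces of $F$. So we can take $\langle F\rangle=\alpha(G)$. The characteristic polynomial $\chi$ of $\alpha$ on $H_1(\langle F\rangle,\Z)$ is integral, with roots in $(0,D]$. Hence $1\le|\chi(0)|\le D^{2g'}$ and all roots are at least $D^{-2g'}$. Finally $\chi(\alpha)=\chi(0)(1-\pi_{\langle F\rangle})$.
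\end{proof}

\begin{lem}\label{gauss}
The Gauss map $z\mapsto T_zZ\subset\Lie G$ of a subvariety $Z$ of degree $D$ is given, in Pl\"ucker coordinates, by forms of degree at most $D$.
\end{lem}
\begin{proof}
Let $n=\dim Z>0$. The Pl\"ucker coordinates are the invariant $n$-forms, which are regular on a resolution of $Z$. A general projection maps $Z$ birationally onto a hypersurface of degree $D$ in $\mathbb P^{n+1}$. By adjunction, these $n$-forms correspond to homogeneous polynomials of degree $D-n-2$.
\end{proof}

\subsection{Intersection numbers}
Let $Z\subset G$ have dimension $n$, and let $a,b,c_i$ be semipositive invariant $(1,1)$-forms. We omit $Z$ from intersection numbers when it is clear. We use two facts, on a resolution of $Z$.
\begin{itemize}
\item[(S)] (Siu's inequality; see \cite{Pop} for transcendental classes.) If $b^n>0$, the class $n\frac{a\cdot b^{n-1}}{b^n}\,b-a$ is pseudo-effective. Hence in all cases
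$$(a\cdot c_1\cdots c_{n-1})(b^n)\le n\,(a\cdot b^{n-1})(b\cdot c_1\cdots c_{n-1}).$$
\item[(H)] (Hodge index theorem; see \cite{DN}.) The form $(x,y)\mapsto x\cdot y\cdot c_1\cdots c_{n-2}$ on real $(1,1)$-classes has at most one positive eigenvalue.
\end{itemize}
The inequality in (S) remains true on the cycle cut on $Z$ by nef rational divisor classes. To see this, approximate them by ample classes and apply Bertini's Theorem.

\subsection{Mobile maps}
Let $\phi$ be a complex linear map from $\Lie G$ to a Hermitian space. Let $\rk_Z\phi$ be its generic rank on the tangent spaces of $Z$, and put
$$\nul_Z\phi=\rk\phi-\rk_Z\phi .$$
Note that $\nul_Z(u\phi)\le\nul_Z\phi$ for any linear map $u$. Let $Z^\circ$ be the open set of smooth points at which the rank is generic. For $z\in Z^\circ(\C)$ let $S(z)=\phi(T_zZ)$, and let $\Pi(z)$ be the projector on $S(z)$.

\begin{D}
The map $\phi$ is immersive on $Z$ if $\rk_Z\phi=\dim Z$. It is mobile on $Z$ if the spaces $S(z)$ have no non-zero vector in common.
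\end{D}

Put $q=|\phi|^2$ and $\rho=\rk_Z\phi$. Let $\mu$ be the probability measure on $Z(\C)$ proportional to $q^\rho L^{n-\rho}$, and define the \emph{mean projector} $\mP=\int\Pi\,d\mu$. Its eigenspace for the eigenvalue $1$ is $\bigcap_zS(z)$. If $\rho>0$, then for every linear map $u$ we have, at each point,
$$\rho\,|u\phi|^2q^{\rho-1}L^{n-\rho}=\tr(u\Pi u^*)\,q^\rho L^{n-\rho}.$$
Suppose that $\phi$ is a real homomorphism. By \eqref{mats}, $\mP$ is a multiple of $\phi\alpha_C\phi^*$ for $C=q^{\rho-1}L^{n-\rho}\cdot Z$. So $\mP$ is a real endomorphism, determined by the intersection numbers of $Z$ with divisors. It depends only on $\phi$ and on the homology class of $Z$, and not on the complex embedding. In particular the projector $u$ with kernel $\bigcap_zS(z)$ is a real endomorphism. We call $u\phi$ the \emph{mobile part} of $\phi$. It is mobile, and $\nul_Z(u\phi)=\nul_Z\phi$.

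The next lemma is a case of Ax's Theorem \cite{Ax}, with a bound. The argument with the Gauss map is classical; compare \cite{Deb}.

\begin{lem}\label{ax}
Let $\phi$ be a complex linear map which is mobile on $Z=\prod Z_i\subset\prod G_i$. There are rational projectors $P_i$ of $G_i$ such that
$$\phi=\phi\circ\textstyle\prod P_i,\qquad \rk_Z\phi=\sum\rk_{Z_i}P_i.$$
If there is a single factor $Z\subset A$, we can arrange that $eP$ is integral for a positive integer $e\le(\deg Z)^{2g(g+1)}$.
\end{lem}
\begin{proof}
The map $S$ is a morphism from $Z^\circ$ to a Grassmannian. Near $z\in Z^\circ(\C)$ the map $\phi\circ\log$ has constant rank, so its level set through $z$ is a germ of manifold $\Lambda$. Along $\Lambda$ the space $S$ is constant, being the tangent space of the local image at one point. Let $F$ be the closure of a component of the fibre of $S$ containing $\Lambda$. Put $B_i=\langle\mathrm{pr}_iF\rangle$ and $B=\prod B_i$. For general $z'\in F$, the tangent space of $\mathrm{pr}_iF$ at $z_i'$ lies in $T_{z_i'}Z_i\subset T_{z'}Z$. Therefore
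$$\phi(\Lie B)\subset S(z),\qquad T_zZ\cap\ker\phi=T_z\Lambda\subset\Lie B.$$
There are only countably many $B$, so one of them occurs for a Zariski dense set of points $z$. Both inclusions are closed conditions, so for this $B$ they hold on all of $Z^\circ$. Mobility gives $\phi(\Lie B)=0$, and we take $P_i=1-\pi_{B_i}$.

Suppose there is one factor. The Pl\"ucker coordinates of $S(z)$ are generically linear in those of $T_zZ$: contract with $n-\rho$ general linear forms and apply $\phi$. For general $z$, Lemma \ref{gauss} and B\'ezout's Theorem give $\deg F\le(\deg Z)^{g+1}$. Now apply Lemma \ref{span} i.
\end{proof}

\subsection{Balanced homomorphisms}
We need a quantitative form of mobility.

\begin{D}
A real homomorphism $\phi:G\to G'$, with $g'=\dim G'>0$, is balanced on $Z$ if it is immersive and $\mP\le1-\frac1{3g'}$.
\end{D}

\begin{lem}\label{balance}
Let the real homomorphism $\phi$ be immersive and mobile on $Z$. There is an invertible real endomorphism $w$ of $G'$ such that all real homomorphisms close enough to $w\phi$ are balanced on $Z$.
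\end{lem}
\begin{proof}
For a real endomorphism $p$ with $0<p\le1$, put
$$v(p)=\frac{|p^{1/2}\phi|^{2n}\cdot Z}{|\phi|^{2n}\cdot Z}=\int\det(p|_{S(z)})\,d\mu=\det p\int\det(p^{-1}|_{S(z)^\perp})\,d\mu ,$$
where $p$ and $p^{-1}$ are restricted as Hermitian forms. Let $\xi$ be a unit eigenvector for the largest eigenvalue of $p^{-1}$. Since $p^{-1}\ge1$, the last integrand is at least $\|p^{-1}\|\,|(1-\Pi)\xi|^2$. By mobility $1-\mP>0$. So $v(p)\ge c\,(\det p)^{1-1/g'}$, with $c>0$ independent of $p$.

Thus $v(p)/(\det p)^{1-1/(2g')}$ tends to infinity as $\det p\to0$, and it attains its minimum at some $p=w^2$, with $w>0$. Let $\mP'$ be the mean projector of $w\phi$, and let $\beta$ be one of its spectral projectors. Differentiating along $w(1-t\beta)w$, for $t\ge0$, gives $\tr(\beta\mP')\le(1-\frac1{2g'})\tr\beta$. Hence $\mP'\le1-\frac1{2g'}$. We conclude by continuity.
\end{proof}

For a unit vector $\xi\in\Lie G'$, let $p_\xi$ be the projector on $\xi^\perp$ and let $q_\xi=|p_\xi\phi|^2$.

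\begin{lem}\label{drop}
If $\phi$ is balanced on $Z$, then for all $\xi$, all $j\le n$ and all semipositive invariant forms $c_i$,
$$q^j\cdot c_{j+1}\cdots c_n\le(3g'n)^j\;q_\xi^j\cdot c_{j+1}\cdots c_n .$$
\end{lem}
\begin{proof}
At each point $q_\xi^n=|(1-\Pi)\xi|^2q^n$. Integrating, we get $q\cdot q_\xi^{n-1}\le q^n\le3g'q_\xi^n$. By (S) the class $3g'n\,q_\xi-q$ is pseudo-effective. Now replace the factors $q$ one at a time.
\end{proof}

\subsection{Heights}
Let $\bar L$ be $L$ with its canonical adelic metric. It is nef. We use adelic $\Q$-line bundles and absolute intersection numbers. A real number also denotes the trivial bundle with constant archimedean metrics whose height is that number.

The height of $Z$ is $h(Z)=\bar L^{n+1}/((n+1)L^n)$. For fixed $G$ and bounded degree, $1+h(Z)$ is comparable to one plus the height of the Chow form of $Z$. We use the following standard consequence of elimination theory. Starting from subvarieties of bounded degree, take components of intersections, singular loci, sums, or images and preimages under fixed homomorphisms. Then the degrees stay bounded, $1+h$ grows at most by a bounded factor, and the field of definition grows by an extension of bounded degree.

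Let $\phi:G\to G'$ be rational and let $\gamma\in G'(\Qb)\otimes\Q$. Let $e$ clear their denominators. The pull-back of $e^{-2}\bar L$ by $z\mapsto e\phi z-e\gamma$ is a nef bundle $\bar q(\phi,\gamma)$, with curvature $|\phi|^2$ and height function $\|\phi z-\gamma\|^2$. If $\phi$ is immersive on $Z$, we put
\begin{equation}\label{height}
h(Z;\phi,\gamma)=\frac{\bar q(\phi,\gamma)^{n+1}}{(n+1)\,|\phi|^{2n}}=e^{-2}\,h(e\phi(Z)-e\gamma).
\end{equation}

We shall use three theorems. In the first two, the variety is projective of dimension $n\ge 1$.
\begin{itemize}
\item[(Y)] (Yuan \cite{Yuan}; \cite[Theorem 5.2.2]{YZ2} in the adelic case.) If $\bar a,\bar b$ are nef and $\bar a^{n+1}>(n+1)\bar a^n\cdot\bar b$, then a positive multiple of $\bar a-\bar b$ has a \emph{small section}, that is, a non-zero section of norm at most $1$ everywhere at all places.
\item[(AH)] (Arithmetic Hodge index theorem \cite[Theorem 1.3]{YZ1}.) On a normal variety, let $\bar a$ be nef with $a$ big, and let $\bar M$ be integrable with $M\cdot a^{n-1}=0$. Then $\bar M^2\cdot\bar a^{n-1}\le0$.
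\item[(P)] (Product Theorem \cite[\S3]{Fal}, \cite{Ev}.) Given $n_1,\dots,n_r\ge1$ and $\eta>0$, there is $C$ with the following property. Let $F\ne0$ be a form on $\prod\mathbb P^{n_i}$ over a number field $K$, of degrees $d_i$ with $d_i/d_{i+1}\ge C$. Suppose that all Taylor coefficients of $F$ at $y$ with $\sum|\alpha_i|/d_i<\eta$ vanish. Then some $y_i$ lies on a proper subvariety of $\mathbb P^{n_i}$ of degree at most $C$, defined over an extension of $K$ of degree at most $C$, whose Chow form has height at most $C(h(F)+\sum_jd_j)/d_i$.
\end{itemize}

\section{The proof of Theorem \ref{main}: The four main steps}

We argue with a \emph{generic} sequence of points of $V$, that is, a sequence which eventually leaves every proper closed subset. The steps are the following.
\begin{itemize}
\item[(0)] We rescale the coordinates so that the sequence becomes bounded. The subgroups then converge to one real relation of rank greater than $d$ (Proposition \ref{limit}).
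\item[(1)] We prove two height inequalities for points on minimal products (Proposition \ref{vojta}).
\item[(2)] With the second inequality we show that the unbounded coordinates alone satisfy no excess of relations (Proposition \ref{high}).
\item[(3)] The excess therefore involves the bounded coordinates, and the first inequality bounds the height of a certain variety in terms of $\varepsilon$. We bound the same height from below in terms of $\deg V$ alone (Proposition \ref{bog}).
\end{itemize}
Steps (0), (1) and (2) adapt the method of \cite{OAI}. Sequences are indexed by $\nu$, which we mostly omit, and we pass freely to subsequences. In this section implied constants may depend on anything except $\nu$. Subvarieties of bounded degree have finitely many homology classes, so we may always suppose their class constant.

\medskip
\noindent\fbox{Part (0)}

\begin{lem}\label{scales}
Let $(x_\nu)$ be a sequence in $A$. Along a subsequence, there are fixed abelian subvarieties $C_0\subsetneq\dots\subsetneq C_k=A$ and sequences of positive integers $t_0=1,t_1,\dots,t_k$ such that:
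\begin{enumerate}
\item $t_{i+1}/t_i\to\infty$ and $\|\pi_{C_i}x\|=O(t_i)$;
\item if $i\ge1$ and the abelian subvariety $C\subset C_i$ is not contained in $C_{i-1}$, then $\|\pi_Cx\|\asymp t_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $n_C=\max(1,\|\pi_Cx\|)$. There are countably many $C$, so we may assume that all ratios $n_C/n_{C'}$ converge in $[0,\infty]$. We have $n_C\le n_{C+C'}\ll n_C+n_{C'}$. Hence, for each order of growth that occurs, there is a largest $C$ for which $n_C$ has at most this order. These subvarieties form a strictly increasing chain $C_0,\dots,C_k$, where $C_0$, possibly zero, corresponds to bounded growth. Take $t_i=\lceil n_{C_i}\rceil$ for $i\ge1$.
\end{proof}

We write $\pi_i=\pi_{C_i}$, $\pi_{-1}=0$ and
$$\Delta=\sum_it_i(\pi_i-\pi_{i-1}),\qquad\tilde x=\Delta^{-1}x .$$
Then $\tilde x$ is bounded and $\Delta^{-1}\to\pi_0$.

\begin{D}
An $\varepsilon$-relation for the sequence is a fixed real endomorphism $\phi$ of $A$, together with a fixed $\gamma\in A(\Qb)\otimes\R$, such that for every real homomorphism $u$ on $A$
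\begin{equation}\label{rel}
\limsup\|u(\phi\tilde x-\gamma)\|\le\varepsilon\,\|u\phi\pi_0\| .
\end{equation}
Its rank is $\rk\phi$.
\end{D}

\begin{propo}\label{limit}
\begin{enumerate}
\item Let $V$ be weak-transverse, and suppose that $S_{d+1}(V,\Oe)$ is dense for every $\varepsilon>0$. Then a translate of $V$ contained in $\langle V\rangle$ has a generic sequence with a $0$-relation, in $\langle V\rangle$, of rank greater than $d$.
\item If $S_{d+1}(V,\Gamma_\varepsilon)$ is dense in $V$, then $V$ has a generic sequence with an $\varepsilon$-relation of rank greater than $d$.
\end{enumerate}
\end{propo}
\begin{proof}
We begin with ii. There are countably many closed subsets of $V$. So there are a generic sequence $x_\nu$, points $\gamma_\nu\in\Gamma$ and projectors $P_\nu=1-\pi_{B_\nu}$ of rank greater than $d$, with $\|P_\nu(x_\nu-\gamma_\nu)\|\le\varepsilon$. Let $\phi_\nu$ be the projector with the same kernel as $P_\nu\Delta$. We may assume that it converges to a projector $\phi$, whose rank is greater than $d$. Put $\gamma_\nu'=\phi_\nu\Delta^{-1}\gamma_\nu$. Since $\phi_\nu\Delta^{-1}=\phi_\nu\Delta^{-1}P_\nu$, we have for every $u$
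$$\|u(\phi_\nu\tilde x-\gamma'_\nu)\|\le\varepsilon\,\|u\phi_\nu\Delta^{-1}\|.$$
For $u=1$ this shows that $\gamma'_\nu$ is bounded. It lies in the finite dimensional space spanned by $\mathrm{End}(A)\Gamma$, so we may assume that it converges. In the limit we get \eqref{rel}.

For i, let $B=\langle V\rangle$ and write $V=V'+p$, with $V'\subset B$ and $p$ in the orthogonal complement $B^\perp$. By weak-transversality, evaluation at $p$ is injective on $\Hom(B^\perp,A)\otimes\Q$, hence on $\Hom(B^\perp,A)\otimes\R$. Choose a generic sequence $x_\nu\in V'$ with $\|P_\nu(x_\nu+p)\|\to0$. Apply Lemma \ref{scales} in $B$, and extend $\Delta$ by the identity on $B^\perp$. The argument above gives $\phi$ of rank greater than $d$ with $\phi(\tilde x+p)\to0$.

Let $\psi=\phi|_B$, and let $u$ be the projector whose kernel is the image of $\psi$. Then $u\phi p=0$, so $u\phi=0$. Thus $\rk\psi=\rk\phi$, and $(\psi^*\psi,-\psi^*\phi p)$ is the required relation.
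\end{proof}

\noindent\fbox{Part (1)}
Fix $G=G_1\times\dots\times G_r$. Consider a sequence of products $Z=\prod Z_i\subset G$, of points $z\in Z$ and of positive integers $t_1,\dots,t_r$. We assume that each $Z_i$ has constant homology class, and that
$$t_{i+1}/t_i\to\infty,\qquad\|z_i\|=O(t_i),\qquad\lambda:=\max_i\frac{1+h(Z_i)}{t_i^2}=O(1).$$
Here we put $\Delta=\mathrm{diag}(t_i)$ and $\tilde z=\Delta^{-1}z$. Since $\Delta$ preserves the tangent spaces of $Z$, composition with $\Delta^{-1}$ changes neither mean projectors nor ratios of intersection numbers of invariant forms on $Z$.

Let $K=K_\nu$ be a number field of definition of the $Z_i$. We call the sequence \emph{minimal} if there is no subsequence along which some $z_i$ lies on a proper subvariety of $Z_i$ of degree $O(1)$ and height $O(\lambda t_i^2)$, defined over an extension of $K$ of degree $O(1)$.

\begin{propo}\label{vojta}
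Suppose that the sequence is minimal, and let $\phi$ be a fixed real homomorphism, immersive on $Z$.
\begin{enumerate}
\item If $t_1=1$, and $\phi$ and the fixed point $\gamma$ are rational, then
$$\|\phi\tilde z-\gamma\|^2\ge h(Z;\phi\Delta^{-1},\gamma)-o(1).$$
\item If $\lambda\to0$ and $\phi\tilde z\to0$, then $\tilde z\to0$.
\end{enumerate}
\end{propo}
\begin{proof}
Both claims are clear if $n=\dim Z$ is zero, so let $n\ge1$. For ii, it suffices to prove
$$\|\phi\tilde z\|^2\ge c\|\tilde z\|^2-o(1)$$
for rational $\phi$ and rational $c$ with $0<c\le|\phi|^{2n}/(2n\,|\phi|^{2n-2}\cdot L)$. Indeed this bound is continuous in $\phi$, and $\tilde z$ is bounded. In case ii we put $\gamma=0$. We may assume that $K$ contains a fixed field over which all fixed data are defined and the abelian varieties are semistable.

\emph{Small sections.} Put $\bar q=\bar q(\phi\Delta^{-1},\gamma)$ and $\bar H=\bar q(\Delta^{-1},0)$. Then
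$$\bar H^{n+1}=(n+1)H^n\sum_ih(Z_i)/t_i^2\ll\lambda H^n .$$
By the parallelogram law, $\bar q+\bar q(\phi\Delta^{-1},-\gamma)-2\bar q(\phi\Delta^{-1},0)$ comes from the base field and has degree $2\|\gamma\|^2\ll\lambda$. So $C(\bar H+\lambda)-\bar q$ is nef for a large constant $C$. It follows that all arithmetic intersection numbers of $\bar q$ and $\bar H$ are $O(\lambda q^n)$.

In case i we may assume that $h(Z;\phi\Delta^{-1},\gamma)>0$. Take $\theta\ge0$ smaller than this height and within $o(1)$ of it, and put $\bar M=\bar q-\theta$. In case ii put $\bar M=(\bar q+C'\lambda)-c\bar H$, with a large constant $C'$. In both cases (Y) applies, in case ii by the choice of $c$. So a multiple $m\bar M$ has a small section $s$ on $Z$. We have to show that $h_{\bar M}(z)\ge-o(1)$.

For a large constant $C''$, (Y) also applies to $C''(\bar H+\lambda)-\bar M$. Increasing $m$, we get a small section $s'$ of $m$ times this bundle. We take $m=m_\nu$ divisible by all $t_i^2$.

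\emph{The index tends to zero.} By minimality, $z$ is eventually a smooth point of $Z$. Let $\iota$ be the least value of $\sum|\alpha_i|t_i^2/m$ over the non-zero Taylor coefficients of $s$ at $z$, in local coordinates on the factors.

Choose linear projections $p_i:Z_i\to\mathbb P^{\dim Z_i}$ with bounded integer coefficients which are finite, and \'etale at $z_i$. The norm $F$ of $ss'$ along $p=\prod p_i$ is a non-zero form over $K$, of degrees $d_i\asymp m/t_i^2$. The coordinates of $Z_i$ satisfy integral equations over those of $\mathbb P^{\dim Z_i}$, which can be read off from the Chow form. Hence the canonical metric on $L|_{Z_i}$ and the pull-back of the standard metric differ by local constants of total size $O(1+h(Z_i))$. Bounding the coefficients of $F$ by its sup norms, we get
$$h(F)\ll\lambda m+\sum_id_i(1+h(Z_i))\ll\lambda m .$$
Also $\sum d_i\ll\lambda m$. Since $s$ divides $p^*F$ and $p$ is \'etale at $z$, the index of $F$ at $p(z)$ is $\gg\iota$. Suppose that $\iota$ stays away from $0$ along a subsequence. Apply (P) to the factors of positive dimension, and pull back by $p_i$. We obtain a subvariety which is excluded by minimality. So $\iota\to0$.

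\emph{The product formula.} Fix a small $\delta>0$. At an infinite place $v$, let $U_v\subset G(\C_v)$ be the image of the ball of radius $\delta$ in the Lie algebra. The curvature of $\bar M$ is an invariant form of bounded size. So $m\bar M$ has a holomorphic frame on $z+U_v$ whose logarithmic norm varies by $O(m\delta^2)$. At a finite place, let $U_v$ be the kernel of reduction. Homomorphisms preserve these kernels, and by Raynaud's uniformization $\bar L$ has an analytic frame of constant norm on each of their cosets. So $m\bar M$ has a frame of constant norm on $z+U_v$.

The variety $Z_i-z_i$ has bounded degree and height $O(t_i^2)$. Near $0$ it is defined by equations of bounded degree and height $O(t_i^2)$, with Jacobian of maximal rank. Take $\dim Z_i$ of the affine coordinates as local parameters. By the implicit function theorem at each place, they parametrize $Z_i-z_i$ on a polydisc of radius $\rho_{i,v}\le1$, in such a way that the product of the polydiscs maps to $U_v$ and
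$$\sum_vn_v\log(1/\rho_{i,v})\le C_\delta\,t_i^2 .$$
Here the $n_v$ are the normalized local degrees, and $C_\delta$ is independent of $\nu$.

A Taylor coefficient of $s$ of weight $\iota$ is a well defined non-zero element of the fibre of $mM$ at $z$. We bound its norm at each place by Cauchy's inequality and sum over the places. This gives
$$m\,h_{\bar M}(z)\ge-C_\delta\sum_i|\alpha_i|t_i^2-O(m\delta^2)=-m\big(C_\delta\,\iota+O(\delta^2)\big).$$
Now let $\nu\to\infty$, and then $\delta\to0$.
\end{proof}

We shall twice apply this proposition after \emph{passing to the quotient}, in the following sense. Let $\psi$ be mobile on $Z$, and let $P_i$ be given by Lemma \ref{ax}. Ranks depend only on homology classes, so the $P_i$ can be taken independent of $\nu$. Let $e'$ be a common denominator, and put $Z_i'=e'P_i(Z_i)$ and $z_i'=e'P_iz_i$. Then $\psi$ is immersive and mobile on $Z'=\prod Z_i'$, and $\psi\tilde z'=e'\psi\tilde z$. A proper subvariety of $Z'_i$ through $z_i'$ gives, by pull-back, a proper subvariety of $Z_i$ through $z_i$, with comparable bounds for its degree, height and field of definition.

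\medskip
\noindent\fbox{Part (2)}
Let $(x_\nu)$ be a generic sequence in $V$ with an $\varepsilon$-relation $(\phi,\gamma)$. We use the notation of Part (0). Let $e$ be a common denominator of the $\pi_i$, and put
$$G=C_0\times\dots\times C_k,\qquad y_i=e\pi_ix,\qquad V_i=e\pi_i(V),\qquad V^\times=\prod_{i=0}^kV_i .$$
The sequence $y_i$ is generic in $V_i$. Put $\tilde y=(y_i/t_i)_i$. Define
$$\sigma(y)=\frac1e\sum_{i=0}^k(\pi_i-\pi_{i-1})y_i,\qquad\tau(y)=(\pi_{i-1}y_i)_{1\le i\le k}.$$
Then $(\sigma,\tau)$ is an invertible rational homomorphism from $G$ to $G'=A\times C_0\times\dots\times C_{k-1}$. We have $\sigma\tilde y=\tilde x$ and $\tau\tilde y\to0$.

Let $u_+$ be the projector whose kernel is the image of $\phi\pi_0$. By \eqref{rel}, $u_+\phi\tilde x$ converges. Put
$$\Phi=(\phi\sigma,\tau),\qquad\Phi^+=(u_+\phi\sigma,\tau),\qquad n_0=\rk\tau-\sum_{i<k}\dim V_i .$$
Note that $\Phi^+$ vanishes on the factor $C_0$ of $G$.

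\begin{propo}\label{high}
We have $\nul_{V^\times}\Phi^+\le n_0$.
\end{propo}
\begin{proof}
For $k=0$ we have $\Phi^+=0$, so let $k\ge1$. For $i\ge1$, let $A_i$ be the orthogonal complement of $C_{i-1}$ in $C_i$. Consider sequences of subvarieties $F_i$, of bounded degree and height $o(t_i^2)$, with
$$y_i\in F_i\subset V_i\cap(y_i+A_i).$$
They exist, because $y_i+A_i=y_{i-1}+A_i$ has height $O(t_{i-1}^2)$. Choose them so that $F=\prod_{i\ge1}F_i$ has the least possible dimension, over all subsequences. We claim that
\begin{equation}\label{claim}
\rk_F(u_+\phi\sigma)=\rk(u_+\phi).
\end{equation}

Otherwise the mobile part $\psi$ of $u_+\phi\sigma$ on $F$ is not zero. Pass to the quotient $F'$, with points $z_i=e'P_iy_i$. Then $\psi\tilde z$ converges. Take $g+1$ subsequences $\nu_0<\dots<\nu_g$, so sparse that $t_{1,\nu_{a+1}}/t_{k,\nu_a}\to\infty$. The products $F'_{\nu_0}\times\dots\times F'_{\nu_g}$, with their $k(g+1)$ factors, form a sequence as in Part (1), with $\lambda\to0$. It is minimal by the choice of $F$. The homomorphism
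$$(w_0,\dots,w_g)\mapsto(\psi w_a-\psi w_0)_{1\le a\le g}$$
is immersive on these products. Indeed its kernel on a general tangent space is isomorphic to $\bigcap_a\psi(T_{w_a}F'_{\nu_a})$. By mobility each further general $w_a$ lowers the dimension of this intersection, until it is zero. Proposition \ref{vojta} ii now gives $\tilde z\to0$ along a subsequence.

On the other hand, $\psi$ is non-zero on some factor $C_i$, and on this factor it kills $C_{i-1}$. So the image of $P_i$ is not contained in $C_{i-1}$, and $\|z_i\|\asymp t_i$ by Lemma \ref{scales} ii. This contradiction proves \eqref{claim}.

For large $\nu$, the point $y_i$ is smooth on $V_i$, and $\pi_{i-1}$ has rank $\dim V_{i-1}$ on $T_{y_i}V_i$. The same then holds at a general point of $F_i$. Since $\tau$ kills the tangent spaces of $F$, \eqref{claim} gives
$$\rk_{V^\times}\Phi^+\ge\sum_{i<k}\dim V_i+\rk(u_+\phi).$$
Finally $\rk\Phi^+=\rk(u_+\phi)+\rk\tau$.
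\end{proof}

\section{The proof of Theorem \ref{main}: Part (3)}

Put $N=g(g+1)$. In this section all implied constants depend only on $g$ and are effectively computable. Our aim is the following bound, which is independent of $Y$, of $\gamma$ and of the second component of $\phi$.

\begin{propo}\label{bog}
There are computable $c_1,\kappa_1>0$, depending only on $g$, with the following property. Let $V\subset A$ be transverse, let $f:A\to G_0$ be a homomorphism, and let $Y\subset G_+$ be any subvariety. Let $\phi=(\phi_0,\phi_+):G_0\times G_+\to G'$ be a rational homomorphism which is balanced on $Z=f(V)\times Y$, with $\dim G'\le N$. Then, for all $\gamma\in G'(\Qb)\otimes\Q$,
$$h(Z;\phi,\gamma)\ge c_1(\deg V)^{-\kappa_1}\|\phi_0f\|^2 .$$
\end{propo}

We first bound the height in terms of a test function. The natural test function is the Gauss map of $V$, but its energy is unbounded when $\phi$ is nearly degenerate. The two lemmas after that allow us to use the Gauss map of a quotient of $V$ instead.

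\subsection{The height and a test function}
We use an index $\alpha$ or $\beta$ for the coordinates of a Hermitian operator on $\Lie G'$, in a basis which is orthonormal for the trace form.

\begin{lem}\label{test}
Let $\phi:G\to G'$ be rational and immersive on $Z$, with $n=\dim Z\ge1$ and $\dim G'\le N$. Let $\tilde Z$ be a resolution of $Z$. Suppose that for every complex embedding there is a smooth function $\Xi$ on $\tilde Z(\C)$, whose values are Hermitian operators on $\Lie G'$ of norm at most $1$, such that
$$\int\tr\big(\Xi(\Pi-\mP)\big)\,d\mu\ge\theta>0,\qquad\sum_\alpha\int d\Xi_\alpha\wedge d^c\Xi_\alpha\wedge q^{n-1}\le\mathcal E\,q^n .$$
Then $\theta^4\ll\mathcal E\,h(Z;\phi,\gamma)$.
\end{lem}
\begin{proof}
We work over a totally imaginary number field, and all integrals are averaged over its infinite places. Write $h=h(Z;\phi,\gamma)$. On $\tilde Z\times\tilde Z$, let $\bar Q_\pm$ be the nef bundles with height functions $\|(\phi z_1-\gamma)\pm(\phi z_2-\gamma)\|^2$. For $0\le s\le\frac12$ put
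$$\bar Q_s=\tfrac{1+s}2\,\bar Q_++\tfrac{1-s}2\,\bar Q_- .$$
By the parallelogram law, $\bar Q_0$ is the sum of the two pull-backs of $\bar q(\phi,\gamma)$. Hence $\bar Q_0^{2n+1}\ll h\,Q_0^{2n}$. By nefness, the same bound holds for all arithmetic intersection numbers of $\bar Q_+$ and $\bar Q_-$.

The curvatures satisfy $\frac12Q_0\le Q_s\le2Q_0$. Computing in $q$-orthonormal bases of the two tangent spaces, we find
$$Q_s^{2n}=J_s\,Q_0^{2n},\qquad J_s=\det\big(1-s^2\,\Pi(z_1)\Pi(z_2)\big).$$
Let $\mu_s$ be the probability measure proportional to $Q_s^{2n}$, so that $\mu_0=\mu\otimes\mu$. At each place put $\Xi'=\Xi-\int\Xi\,d\mu$ and
$$F(z_1,z_2)=\tr\big(\Xi'(z_1)\,\Xi'(z_2)\big).$$
Then $\int F\,d\mu_0=0$ and $\int dF\wedge d^cF\wedge Q_s^{2n-1}\ll\mathcal E\,Q_0^{2n}$.

For rational $s$ let $\bar M=\frac12(\bar Q_+-\bar Q_-)-c\,\bar Q_s$, with $c$ chosen so that $M\cdot Q_s^{2n-1}=0$. Then $|c|\le2$. Multiply the archimedean metrics of $\bar M$ by $\exp(-tF)$ and apply (AH). We get a quadratic polynomial in $t$ which is never positive. Its discriminant gives
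$$\Big(\int F\,M\wedge Q_s^{2n-1}\Big)^2\ll\big|\bar M^2\cdot\bar Q_s^{2n-1}\big|\int dF\wedge d^cF\wedge Q_s^{2n-1}\ll h\,\mathcal E\,(Q_0^{2n})^2 .$$
The derivative of $\int F\,d\mu_s$ with respect to $s$ is $2n\int F\,M\wedge Q_s^{2n-1}$, divided by the number $Q_s^{2n}$. Hence $|\int F\,d\mu_s|\ll(h\mathcal E)^{1/2}$. Since $0\le J_s\le1$, also
$$\Big|\int FJ_s\,d\mu_0\Big|\ll(h\mathcal E)^{1/2}\qquad\text{for }0\le s\le\tfrac12 .$$
This integral is a polynomial in $s$ of degree at most $2n$, so its coefficients obey the same bound. At each place, the coefficient of $-s^2$ is
$$\int F\,\tr\big(\Pi(z_1)\Pi(z_2)\big)\,d\mu_0=\sum_{\alpha,\beta}\Big(\int\Xi'_\alpha\Pi_\beta\,d\mu\Big)^2\ge\frac1{N^2}\Big(\int\tr(\Xi'\Pi)\,d\mu\Big)^2\ge\frac{\theta^2}{N^2}.\qedhere$$
\end{proof}

\subsection{Nearly degenerate maps}
The point of the next lemma is that its constant does not depend on $A$.

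\begin{lem}\label{loj}
There is a computable integer $\kappa_2$, depending only on $g$, with the following property. Let $X\subset A$ have dimension $d'$ and degree $D$, and let $1\le j\le d'$. Let $\phi$ be a complex linear map of norm at most $1$ from $\Lie A$ to a Hermitian space of dimension at most $N$. Then there is a complex linear map $\psi$ with $\rk_X\psi<j$ and
$$\|\phi-\psi\|^{\kappa_2}\le(2D)^{\kappa_2}\;|\phi|^{2j}\cdot L^{d'-j}\cdot X .$$
\end{lem}
\begin{proof}
Identify $\Lie A$ isometrically with $\C^g=\R^{2g}$, so that $L$ is the standard symplectic form. Let $\zeta\in H_{2j}(A,\R)=\bigwedge^{2j}\R^{2g}$ be the class of $L^{d'-j}\cdot X$. Its norm is $O(D)$, and it is fixed by the complex structure $J$. The function $f(\zeta,\psi)=\langle|\psi|^{2j},\zeta\rangle$ is a universal polynomial with rational coefficients. For our $\zeta$, it vanishes if and only if $\rk_X\psi<j$.

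Fix generators $I_1,\dots,I_l$, with integer coefficients, of the invariants of $\mathrm{Sp}_{2g}$ on $\bigwedge^{2j}\R^{2g}$. There is a symplectic basis of $H_1(A,\Q)$ in which all of $H_1(A,\Z)$ has integer coordinates. So the $I_a(\zeta)$ are integers, of size at most $(2D)^{O(1)}$. Consider the real algebraic set
$$\Omega=\{\zeta'\;:\;J\zeta'=\zeta',\ I_a(\zeta')=I_a(\zeta)\text{ for all }a\}.$$
A symmetric matrix $S$ in the Lie algebra of $\mathrm{Sp}_{2g}(\R)$ anticommutes with $J$. Hence $\langle S\zeta',\zeta'\rangle=0$ for $\zeta'\in\Omega$. By the real Kempf--Ness theorem \cite{RS}, the orbit of $\zeta'$ under $\mathrm{Sp}_{2g}(\R)$ is closed, and it meets $\Omega$ in a single orbit of $\mathrm U(g)$. Closed real orbits with the same invariants lie in one complex orbit, so they are finite in number. Thus $\Omega$ is a finite union of orbits of $\mathrm U(g)$.

Let $\delta(\zeta',\psi)$ be the distance from $\psi$ to the zero set of $f(\zeta',\cdot)$. It is invariant under $\mathrm U(g)$ and $1$-Lipschitz in $\psi$. So it is continuous on the compact set $\Omega\times\{\|\psi\|\le1\}$, where it is at most $1$. By quantifier elimination \cite[Chapter 14]{BPR}, its graph is described by polynomials of bounded degree with integer coefficients of size at most $(2D)^{O(1)}$.

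We now use the effective \L ojasiewicz inequality \cite{Sol}, \cite{BM}. Consider continuous semialgebraic functions $f,\delta$ on a compact semialgebraic set, with $\delta=0$ wherever $f=0$. Suppose that these data are described by integer polynomials with coefficients at most $T\ge2$ in absolute value. Then $|\delta|^m\le T^{C}|f|$ for some $m\le C$, where $C$ is computable from the degrees and the number of variables. Applied at $(\zeta,\phi)$, this proves the lemma.
\end{proof}

\subsection{Sums without cancellation}
If a sum of two subvarieties has less than the expected dimension, then it has a stabilizer of positive dimension; see \cite{Deb}. We need a version of this fact in which no degree appears. We write $\tr_Ha$ for the trace of a Hermitian form $a$ with respect to $H$, on a tangent space of $Z$.

\begin{lem}\label{kneser}
There is a computable $C$, depending only on $g$, with the following property. Let $\phi=\phi'+\phi''$ be balanced on $Z$, with $n=\dim Z\ge1$ and $\dim G'\le N$. Put
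$$H=|\phi'|^2+|\phi''|^2,\qquad j=\rk_Z\phi',\qquad\eta=j-\tr_H|\phi'|^2\ge0 .$$
If $\int\eta\,H^n\le H^n/C$, then $H^n\le C\,q^n$.
\end{lem}
\begin{proof}
Suppose we have counterexamples with $C\to\infty$. We may fix $n$, $j$ and the Hermitian space $E=\Lie G'$. We regard $H$ and $q$ as the forms $|v'|^2+|v''|^2$ and $|v'+v''|^2$ on $E\oplus E$. Push the probability measure proportional to $H^n$ to the Grassmannian of $n$-planes $W\subset E\oplus E$, by $z\mapsto(\phi',\phi'')(T_zZ)$. Intersection numbers of Hermitian forms on $E\oplus E$, divided by $H^n$, are then integrals of continuous functions of $W$.

Pass to a weak limit of these measures. The limiting intersection numbers satisfy (H) and Lemma \ref{drop}, and $q^n=0$. On almost every $W$ the first projection has rank at most $j$ and $\eta=0$. So the eigenvalues of $|v'|^2$ with respect to $H$ are $0$ or $1$. This means that $W=W'\oplus W''$ for subspaces $W',W''$ of $E$. Put $S=W'+W''$ and $U=W'\cap W''$, with projectors $\Pi_S$ and $\Pi_U$. On $W$ the form $q$ has rank $\dim S$ and kernel $\{(v,-v):v\in U\}$.

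Let $\rho$ be the largest integer with $q^\rho H^{n-\rho}>0$. Then $1\le\rho<n$, and $\dim S\le\rho$ almost everywhere. Let $\mathbb E$ denote the mean for the limit measure weighted by $q^\rho H^{n-\rho}$. This weighted measure is carried by the planes with $\dim S=\rho$. Consider
$$I(x,y)=x\cdot y\cdot q^{\rho-1}H^{n-\rho-1}.$$
We have $2I(H,H)\ge I(q,H)>0$. For Hermitian operators $\alpha,\beta$ on $E$, define the forms $\alpha^+=\langle\alpha(v'+v''),v'+v''\rangle$ and $\beta'=\langle\beta v',v'\rangle$. Evaluating on each $W$, we find
$$\frac{I(\alpha^+,\beta')}{I(q,H)}=\frac{\mathbb E\big[\tr(\alpha\Pi_S)\tr(\beta\Pi_U)\big]}{2\rho(n-\rho)},\qquad\frac{I(\alpha^+,H)}{I(q,H)}=\frac{\mathbb E\tr(\alpha\Pi_S)}\rho .$$
Since $\dim S\le\rho$, the form $I$ vanishes on the space of all $\alpha^+$, which contains $q$. Choose $c$ so that $\alpha^+-cq$ is orthogonal to $H$. This vector is isotropic, so by (H) it lies in the kernel of $I$. Pairing it with $\beta'$ gives
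$$\mathbb E\big[\tr(\alpha\Pi_S)\tr(\beta\Pi_U)\big]=\mathbb E\tr(\alpha\Pi_S)\;\mathbb E\tr(\beta\Pi_U).$$
Sum over $\alpha=\beta$ in an orthonormal basis. Since $U\subset S$, we obtain
$$\tr\mathbb E\Pi_U=\tr(\mathbb E\Pi_S\;\mathbb E\Pi_U).$$
The left side is $n-\rho>0$. Hence $\mathbb E\Pi_S$ has the eigenvalue $1$. So some unit vector $\xi$ lies in almost every $S$ of dimension $\rho$. Then $q_\xi^\rho H^{n-\rho}=0$, which contradicts Lemma \ref{drop}.

What we have proved is a statement on measures on a Grassmannian, which involves the integrals of finitely many fixed rational functions. By Carath\'eodory's Theorem it is enough to consider measures with support of bounded cardinality. So for each integer $C$ the statement is decidable, by Tarski's Theorem, and a valid $C$ can be computed.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{bog}]
\emph{Step 1: normalization.} We may assume $\phi_0f\ne0$ and, after scaling $\phi$ and $\gamma$, that $\frac12\le\|\phi_0f\|\le1$. Since $\phi$ is mobile on $Z$, the map $\phi_0f$ is mobile on $V$. Lemma \ref{ax} gives a projector $P_0$, with denominator $e_0\le(\deg V)^{O(1)}$. We replace $f$ by $e_0P_0$, and $\phi_0$ by $\phi_0f/e_0$. Then $\phi$ remains immersive, and the image of $Z$ under a multiple of $\phi$ does not change. So neither $\mP$ nor the height \eqref{height} changes.

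Now $Z=X\times Y$, where $X=e_0P_0(V)\subset A$ has dimension $d'\ge1$ and degree at most $e_0^{2g}\deg V$. As $V$ is transverse, $\langle X\rangle$ is the image of $P_0$. For a linear map $\psi$ on $\Lie A$ put
$$a_i(\psi)=|\psi|^{2i}\cdot L^{d'-i}\cdot X,\qquad a_{d'+1}(\psi)=0 .$$
By Lemma \ref{span} ii there is $R_1\ll(\deg V)^{O(1)}$ with $\deg X\le R_1$ and $a_1(\phi_0)\ge1/R_1$. We take $R_1$ larger than a suitable constant depending on $g$. It suffices to prove $h(Z;\phi,\gamma)\ge R_1^{-O(1)}$.

\emph{Step 2: the quotient.} Put $R_{i+1}=R_i^{5\kappa_2}$. Let $j\ge1$ be the least index with $a_{j+1}(\phi_0)\le1/R_{j+1}$, and put $R=R_j$. Then
$$R\le R_1^{O(1)},\qquad\deg X\le R,\qquad a_j(\phi_0)\ge1/R .$$
By Lemma \ref{loj} there is $\psi$ with $\rk_X\psi\le j$ and $\|\psi-\phi_0\|\le R^{-3}$. If $j=d'$ we simply take $\psi=\phi_0$.

Let $L_X$ and $L_Y$ be the pull-backs of $L$ from the two factors, and let $m=\dim Y$. Lemma \ref{drop}, applied with $L_X^{d'-j}L_Y^m$, gives $a_j(p_\xi\phi_0)\gg1/R$ for every unit vector $\xi$. Replacing $\phi_0$ by $\psi$ changes this number by $O(R^{-2})$, so it stays positive. Thus $\psi$ has rank $j$ on $X$ and is mobile. By Lemma \ref{ax}, $\psi=\psi P$ for a rational projector $P$ with denominator $e\le R^{O(1)}$, such that
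$$X'=eP(X)$$
has dimension $j$. Its degree is at most $e^{2g}R$. Moreover $\|\phi_0(1-P)\|\le R^{-3}$, so
\begin{equation}\label{low}
a_i(\phi_0P)\ge a_j(\phi_0P)\ge\frac1{2R}\qquad\text{for }i\le j .
\end{equation}

\emph{Step 3: no cancellation.} Put $\phi'=(\phi_0P,0)$ and $\phi''=\phi-\phi'$. Let $a=|\phi'|^2$, $b=|\phi''|^2$ and $H=a+b$, and let $\eta$ be as in Lemma \ref{kneser}. For $i<j$ apply (S) on the cycle $a^i\cdot Z$:
$$(a^{i+1}L_X^{d'-i-1}L_Y^m)\,(a^ib^{n-i})\le n\,(a^{i+1}b^{n-i-1})\,(a^i\,b\,L_X^{d'-i-1}L_Y^m).$$
The first factor is at least $\deg Y/(2R)$, by \eqref{low}. The last is at most $R^{-5}\deg Y$, because $b\le R^{-6}L$ on $X\times\{y\}$. The degree of $Y$ cancels, and we get $a^ib^{n-i}\ll R^{-4}H^n$. Since $a^{j+1}=0$ on $Z$,
$$\int\eta\,H^n=jH^n-n\,a\cdot H^{n-1}=\sum_{i<j}(j-i)\binom ni\,a^ib^{n-i}\ll R^{-4}H^n .$$
So Lemma \ref{kneser} applies. As $q\le2H$ at each point, we obtain
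\begin{equation}\label{defect}
H^n\ll q^n,\qquad\int\eta\,d\mu\ll R^{-4}.
\end{equation}

Let $\ell=|P|^2$. Both $\ell$ and $a$ are pulled back from $X'$. On $X'$ the ratio $\ell\cdot a^{j-1}/a^j$ is at most $2R^2$, by \eqref{low}. By (S), the class $2gR^2a-\ell$ is pseudo-effective on $X'$, hence on $Z$. Together with \eqref{defect} this gives
\begin{equation}\label{slow}
\ell\cdot q^{n-1}\ll R^2\,a\cdot q^{n-1}\ll R^2q^n .
\end{equation}
These estimates rest on intersection numbers of divisors, so they hold for every complex embedding.

\emph{Step 4: the test function.} For a general point $z=(x,y)$, let $\Pi'(z)$ be the projector on $P(T_xX)$, which is a tangent space of $X'$. It extends smoothly to a suitable resolution $\tilde Z$. Put
$$\Xi=\phi_0\,\Pi'\,\phi_0^* .$$
Then $0\le\Xi\le1$, and the image of $\Xi(z)$ is $\phi'(T_zZ)$.

The form $\sum d\Xi_\alpha\wedge d^c\Xi_\alpha$ is at most a constant times the pull-back of the Fubini--Study form by the Gauss map of $X'$. By Lemma \ref{gauss}, the class of this pull-back is $(\deg X')e^2\ell$ minus an effective class. By \eqref{slow} we can take $\mathcal E=R^{O(1)}$ in Lemma \ref{test}.

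It remains to find $\theta$. Consider a point where $\eta\le\frac12$. The $j$ non-zero eigenvalues of $a$ with respect to $H$ are at least $1-\eta$. So every vector of $\phi'(T_zZ)$ is of the form $\phi'v$, with $v\in T_zZ$ and $|\phi''v|^2\le2\eta|\phi'v|^2$. Since $(1-\Pi)\phi'v=-(1-\Pi)\phi''v$, we get
$$\tr\big(\Xi(1-\Pi)\big)\le2\eta\,\tr\Xi .$$
This is also true, trivially, where $\eta>\frac12$. By \eqref{defect},
\begin{equation}\label{err}
\int\tr\big(\Xi(1-\Pi)\big)\,d\mu\ll R^{-4}.
\end{equation}

For a non-zero $v$ as above we have $q(v)\le4a(v)\le4\|\Xi\|\,\ell(v)$. Hence $\tr\Xi\cdot\tr_q\ell\ge\frac14$ wherever $\eta\le\frac12$. By \eqref{slow}, the mean of $\tr_q\ell$ is $O(R^2)$. So on a set of measure at least $\frac12$ we have both $\eta\le\frac12$ and $\tr_q\ell\ll R^2$. It follows that $\int\tr\Xi\,d\mu\gg R^{-2}$. Since $\phi$ is balanced, \eqref{err} gives
$$\int\tr\big(\Xi(\Pi-\mP)\big)\,d\mu\ge\frac1{3N}\int\tr\Xi\,d\mu-O(R^{-4})\gg R^{-2}.$$
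Lemma \ref{test} now yields $h(Z;\phi,\gamma)\ge R^{-O(1)}$.
\end{proof}

\section{The proof of Theorem \ref{main}: Conclusion}

\begin{thm}\label{key}
Let $V$ be transverse in $A$. If a generic sequence in $V$ has an $\varepsilon$-relation of rank greater than $d$, then $\varepsilon^2\ge c_1(\deg V)^{-\kappa_1}$.
\end{thm}
\begin{proof}
We use the notation of Part (2). Note that $\dim G'\le N$. Consider sequences of subvarieties $Y_i$ with $y_i\in Y_i\subset V_i$, of bounded degree and height $O(t_i^2)$, defined over number fields of bounded degree. The $V_i$ themselves are an example. Choose them so that $Y=\prod_{i=0}^kY_i$ has the least possible dimension, over all subsequences. By Northcott's Theorem there are finitely many possible $Y_0$. As $y_0$ is generic, $Y_0=V_0$ for large $\nu$.

Let $l$ be the codimension of $Y$ in $V^\times$. Since $\dim V_k=d<\rk\phi$,
$$\nul_Y\Phi\ge\rk\phi+\rk\tau-\dim V^\times+l\ge1+n_0+l .$$
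Let $\Psi=u\Phi$ be the mobile part of $\Phi$ on $Y$, and let $P_i$ be the projectors given by Lemma \ref{ax}.

We claim that $\Psi$ is not zero on the factor $C_0$. For large $\nu$, the variety $Y_i$ meets the open set of smooth points of $V_i$ at which $P_i$ has its generic rank, because it contains $y_i$. Therefore
$$\rk_{V^\times}\Psi\le\sum_i\rk_{V_i}P_i\le\sum_i\rk_{Y_i}P_i+l=\rk_Y\Psi+l .$$
Since $\nul_Y\Psi=\nul_Y\Phi$, it follows that $\nul_{V^\times}\Psi\ge1+n_0$. If $\Psi$ vanished on $C_0$, then $u$ would kill the image of $(\phi\pi_0,0)$, and we would have $\Psi=u\Phi^+$. This contradicts Proposition \ref{high}, and proves the claim.

Pass to the quotient $Z=\prod Z_i$, with $Z_i=e'P_i(Y_i)$ and $z_i=e'P_iy_i$. Here $\lambda\asymp1$, and the sequence is minimal by the choice of $Y$. We have $Z_0=f(V)$ for $f=ee'P_0\pi_0$. Let $w$ be given by Lemma \ref{balance} for $\Psi$ on $Z$, and put
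$$\Theta=w\Psi/e',\qquad\gamma'=wu(\gamma,0).$$
The component $\Theta_0$ of $\Theta$ on $C_0$ satisfies $\Theta_0f=wu(\phi\pi_0,0)$, which is not zero by the claim. Moreover $\Theta\tilde z=wu(\phi\tilde x,\tau\tilde y)$. So \eqref{rel} gives
$$\limsup\|\Theta\tilde z-\gamma'\|\le\varepsilon\,\|\Theta_0f\| .$$

Let $(\Theta'',\gamma'')$ be rational and close to $(\Theta,\gamma')$. Then $\Theta''$ is balanced on $Z$. So is $\Theta''\Delta^{-1}$, where $\Delta=\mathrm{diag}(t_i)$, and it has the same first component because $t_0=1$. Propositions \ref{vojta} i and \ref{bog} give
$$\liminf\|\Theta''\tilde z-\gamma''\|^2\ge c_1(\deg V)^{-\kappa_1}\|\Theta''_0f\|^2 .$$
As $\tilde z$ is bounded, we can let $(\Theta'',\gamma'')$ tend to $(\Theta,\gamma')$. Comparing the two bounds and dividing by $\|\Theta_0f\|^2$, we obtain the theorem.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
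For ii, take $c(g)=\frac12c_1^{1/2}$ and $\kappa(g)=\frac12\kappa_1$. If $S_{d+1}(V,\Gamma_\varepsilon)$ were dense, Proposition \ref{limit} ii would contradict Theorem \ref{key}.

If i were false, Proposition \ref{limit} i would give a $0$-relation of rank greater than $d$ on a translate $V'\subset\langle V\rangle$ of $V$. Then $\dim\langle V\rangle>d$, so $V'$ is a proper transverse subvariety of $\langle V\rangle$. This contradicts Theorem \ref{key}, applied in $\langle V\rangle$.
\end{proof}

\section{The size of the exponent}\label{example}

A negative power of the degree is necessary in Theorem \ref{main} ii, and its exponent has to grow with $g$.

\begin{propo}
Let $E$ be an elliptic curve, and give $E^g$ the product polarization. For $1\le d<g$ there are a constant $C$ and transverse subvarieties $V\subset E^g$, of dimension $d$ and arbitrarily large degree, such that $S_{d+1}(V,\Oe)$ is dense in $V$ for $\varepsilon=C(\deg V)^{-(g-d)/2}$.
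\end{propo}
\begin{proof}
Put $k=g-d$ and fix a transverse curve $X\subset E^{k+1}$. For a positive integer $a$ consider the automorphism
$$M(x)=(x_1+ax_2,\;\dots,\;x_k+ax_{k+1},\;x_{k+1}).$$
The variety $V=M(X)\times E^{d-1}$ is transverse, and $\deg V\asymp a^2$.

There are infinitely many $x\in X$ for which $x_1+ax_2$ is torsion. They lie in proper algebraic subgroups, so their height is bounded independently of $a$, by \cite[Theorem 1]{V03}. The points $y=(Mx,\zeta)$, with such $x$ and with $\zeta$ torsion, are dense in $V$. The coordinates $y_1,y_{k+2},\dots,y_g$ are torsion, and up to torsion
$$\sum_{i=2}^{k+1}(-a)^{i-1}y_i=x_1 .$$
These $d$ coordinates and the last linear form are mutually orthogonal. They define an abelian subvariety $B$ of codimension $d+1$. The vector of coefficients of the last form has length at least $a^k$. Hence $\|(1-\pi_B)y\|\le a^{-k}\|x_1\|\ll(\deg V)^{-k/2}$.
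\end{proof}

We believe that this example is the worst one.

\begin{con}
Theorem \ref{main} ii holds with $\varepsilon=c(g)(\deg_LV)^{-\frac12\cod V}$.
\end{con}

Nothing is lost in sections 3 and 5. The conjecture would therefore follow from Proposition \ref{bog} with $\kappa_1=\cod V$. The main loss in our proof of that proposition comes from Lemma \ref{loj}, and we do not know how to avoid it.

\end{document}
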